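\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{claim}[proposition]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\def\BZ{\mathbb Z}
\def\BQ{\mathbb Q}
\def\BS{\mathbb S}
\def\Lie{\mathfrak L}
\def\N{\mathcal N}
\def\E{\mathcal E}
\def\la{\langle}
\def\ra{\rangle}
\def\one{\mathbf 1}
\def\ext{{\wedge}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\ob}{ob}

\begin{document}

\title{Massey products of branched covers and derivatives of the Jones polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mullins and Garoufalidis expressed the first derivative at $-1$ of the Jones polynomial of a link through its signature and the Casson-Walker-Lescop invariant of its 2-fold branched cover. Their formula reads $0=0$ once the nullity $\nu$ of the link is at least 3. We show that the Jones polynomial vanishes at $-1$ to order at least $\lceil\nu/2\rceil$, which is optimal. For every even $\nu$ we calculate the derivative of order $\nu/2$ from the signature, the torsion of the cover and its triple Massey products. We prove corresponding results for longer Massey products. As a consequence, Eisermann's two conditions on the Jones polynomial of a ribbon link hold for all topologically slice links.
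\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An oriented link $L$ in $S^3$ determines a closed oriented 3-manifold, its {\em 2-fold branched cover} $\Sigma^2_L$, and two concordance invariants, the {\em signature} $\sigma(L)$ and the {\em nullity} $\nu(L)=b_1(\Sigma^2_L)$. The {\em Jones polynomial} is defined without reference to the cover, but it meets the cover at $t=-1$. We normalize it by $J_{\rm unknot}=1$ and
$$tJ_{L^+}-t^{-1}J_{L^-}=(t^{1/2}-t^{-1/2})J_{L^0}.$$
Near $t=-1$ we use the branch with $(-1)^{1/2}=i$, and the positive Hopf link has signature $-1$. It is classical that
\begin{equation}\label{eq.det}
J_L(-1)=i^{\sigma(L)}\,|H_1(\Sigma^2_L;\BZ)|,
\end{equation}
where an infinite group has order $0$. Mullins \cite{Mu} for $\nu(L)=0$, and Garoufalidis \cite[Theorem 1]{Ga} in general, proved that
\begin{equation}\label{eq.MG}
i^{\sigma(L)+\nu(L)}\lambda(\Sigma^2_L)=\tfrac16J_L'(-1)+\tfrac14J_L(-1)\sigma(L),
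\end{equation}
where $\lambda$ is the Casson-Walker-Lescop invariant \cite{Le} in Walker's normalization.

Later work went in two directions. Garoufalidis and Kricker \cite{GK} treated the $p$-fold covers of knots that are rational homology spheres. Eisermann \cite{Ei} studied the whole Taylor series of $J_L$ at $-1$. He showed that for a ribbon link it vanishes to order $|L|-1$, where $|L|$ is the number of components (see also \cite{Su}), and he asked whether this remains true for slice links. Special families were examined in \cite{DSYG}. We know of no earlier general result that relates the higher derivatives of $J_L$ at $-1$ to the cover.

When the nullity is large, all that is left of \eqref{eq.MG} is the corollary, drawn in \cite{Ga} for $\nu(L)\geq4$, that $J_L(-1)=J'_L(-1)=0$. Our aim is to find the formula that takes its place.

Let $M$ be a closed oriented 3-manifold and $\alpha_1,\dots,\alpha_\nu$ a basis of $H^1(M;\BZ)$. Call $M$ {\em $\ell$-free} if all Massey products of length less than $\ell$ vanish on $H^1(M;\BQ)$. The products of length $\ell$ then give well-defined rational numbers
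$$\mu(a_0,a_1,\dots,a_\ell)=\pm\big(\alpha_{a_0}\cup\la\alpha_{a_1},\dots,\alpha_{a_\ell}\ra\big)[M].$$
Section \ref{sub.massey} gives the precise definitions and fixes the sign. Let $\Lambda$ be the exterior algebra over $\BQ$ on $\xi_1,\eta_1,\dots,\xi_\nu,\eta_\nu$. Write $\int$ for the coefficient of $\eta_1\xi_1\cdots\eta_\nu\xi_\nu$, and put $q_{ab}=\eta_a\xi_b+\eta_b\xi_a$. If $M$ is $(2m-1)$-free, set
$$W_m(M)=\frac{4^{m-1}}{2m}\sum_{a_1,\dots,a_{2m}}\mu(a_1,\dots,a_{2m})\,q_{a_1a_2}q_{a_3a_4}\cdots q_{a_{2m-1}a_{2m}}.$$
If moreover $\nu=km$, we obtain a topological invariant
$$\lambda_m(M)=|\Tor H_1(M;\BZ)|\int\frac{W_m(M)^k}{k!}.$$

\begin{theorem}\label{thm.1}
Let $L$ be an oriented link of nullity $\nu$. Let $m\geq2$ be such that $\Sigma^2_L$ is $(2m-1)$-free; the value $m=2$ is allowed for every link. Put $k=\lfloor\nu/m\rfloor$.
\begin{itemize}
\item[(a)] $J_L$ vanishes at $-1$ to order at least $\nu-k$.
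\item[(b)] If $\nu=km$, then
\begin{equation}\label{eq.main}
i^{\sigma(L)+\nu(L)}\lambda_m(\Sigma^2_L)=\frac{1}{(\nu-k)!}\,J_L^{(\nu-k)}(-1).
\end{equation}
\item[(c)] For all $m\geq 2$ and $\nu\geq0$, the bound in {\rm(a)} is attained.
\end{itemize}
\end{theorem}

In particular, every link satisfies $J_L^{(j)}(-1)=0$ for $j<\nu(L)/2$, and every link of nullity $2k$ satisfies $J_L^{(k)}(-1)=k!\,i^{\sigma(L)+2k}\lambda_2(\Sigma^2_L)$.

\begin{remark}
For $b_1(M)=2$ one finds $\lambda_2(M)=12\,|\Tor H_1(M)|\,\mu(1,1,2,2)$. This is $6\lambda(M)$, by Lescop's description of $\lambda$ in that case \cite[Chapter 5]{Le}. So for $m=\nu=2$, equation \eqref{eq.main} is \eqref{eq.MG}.
\end{remark}

\begin{remark}
The positive torus link $T(5,10)$ has $\nu=4$ and $\sigma=-24$. Its cover is the circle bundle of Euler number $-1$ over a surface of genus 2, for which
$$W_2=-2\,(q_{11}q_{22}-q_{12}^2+q_{33}q_{44}-q_{34}^2+2q_{13}q_{24}-2q_{14}q_{23}),\qquad\lambda_2=240.$$
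In agreement with \eqref{eq.main}, its Jones polynomial is
$$t^{-18}+t^{-20}+t^{-22}+4t^{-29}+4t^{-31}+5t^{-36}=240(1+t)^2+O((1+t)^3).$$
\end{remark}

\begin{remark}
When $m$ does not divide $\nu$, we obtain the optimal order of vanishing but we do not identify the next coefficient. In particular, we do not know whether $J_L^{((\nu+1)/2)}(-1)$ is determined by the signature and the cover for odd $\nu\geq3$. We neither use \eqref{eq.MG} nor reprove its cases $\nu\leq1$.
\end{remark}

Letting $m$ grow, we answer Eisermann's question.

\begin{corollary}\label{cor.slice}
Let $L=K_1\cup\dots\cup K_c$ be a topologically slice link. Then
$$\hat J_L=J_L/(t^{1/2}+t^{-1/2})^{c-1}$$
lies in $\BZ[t^{\pm1}]$, and $\hat J_L(-1)\equiv J_{K_1}(-1)\cdots J_{K_c}(-1) \bmod 32$.
\end{corollary}

For ribbon links these are Theorems 1 and 2 of \cite{Ei}. Hence neither condition can detect a slice link that is not ribbon.

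The vanishing statement for $m=2$ has an integral refinement, which has content for knots as well.

\begin{theorem}\label{thm.2}
Let $H_1(\Sigma^2_L;\BZ)\cong\BZ/d_1\oplus\dots\oplus\BZ/d_r$ with $d_1\,|\,d_2\,|\cdots|\,d_r$, zeros being allowed. Write $t^{(|L|-1)/2}J_L(t)=\sum_ja_j(1+t)^j$ in $\BZ[[1+t]]$. If $2j<r$, then $a_j$ is a multiple of $d_1d_2\cdots d_{r-2j}$.
\end{theorem}

We write $J_L$ as a finite Berezin integral with a quartic action. We then show that the critical points of the action are colorings of $L$ by points of the supersphere $S^{0|2}$, so that they are governed by $\pi_1(\Sigma^2_L)$.

Several ingredients have precedents. The Gaussian case is the fermionic model of the Alexander polynomial of Kauffman and Saleur \cite{KS}. Expansions around the Burau representation are used in \cite{Ro,BV}. The Jones representations at $-1$ were related to the homology of double covers in \cite{Ka,EJ}, and Kasahara \cite{Ka} expanded around that point in genus 2. A hidden supersphere symmetry of a quartic fermionic action appears in \cite{CJSSS}, and a duality between $osp(1|2)$ and $su(2)$ link invariants in \cite{ERRS}. The change of variables in Lemma \ref{lem.sphere} is modelled on one for set-theoretic solutions of the Yang-Baxter equation \cite{LYZ,So}. Theorem \ref{thm.1}(a) is analogous to the bounds of Cochran and Melvin \cite{CM} for quantum invariants of 3-manifolds.

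\section{A reduction of Theorem \ref{thm.1} to exterior algebra}\label{sec.red}

Write $L$ as the closure of a braid $\beta=\sigma_{j_1}^{c_1}\cdots\sigma_{j_N}^{c_N}$, $c_r=\pm1$, on $n$ strands. After a stabilization we may assume that $n$ is {\em odd}. Put $w=\sum c_r$ and $s=t^{-1}$. In every action below, the letters of $\beta$ are applied in the order in which they are written.

Let $B_j(s)$ be the $n\times n$ Burau matrix. It is the identity except for the block $\left(\begin{smallmatrix}1-s&s\\1&0\end{smallmatrix}\right)$ in positions $j,j+1$. A matrix $A$ induces an operator $\ext A$ on the exterior algebra with generators $e_1,\dots,e_n$. Let $\Pi_j$ be the projection onto the span of the monomials that contain $e_j\wedge e_{j+1}$. The operators
$$T_j^{\,c}=\ext B_j(s)^c+(1+s^c)\Pi_j,\qquad c=\pm1,$$
are inverse to each other. Encode monomials by words in $0,1$, so that the exterior algebra becomes a tensor product of $n$ planes. Then $T_j$ acts on the factors $j,j+1$ by
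$$[00]\mapsto[00],\quad[11]\mapsto[11],\quad[01]\mapsto s[10],\quad[10]\mapsto[01]+(1-s)[10].$$
This is the usual $R$-matrix of the Jones polynomial \cite{J,Tu}. The $T_j$ satisfy the braid relations and $T_j-sT_j^{-1}=1-s$. Put
$$T_\beta=T_{j_N}^{c_N}\cdots T_{j_1}^{c_1},\qquad D={\rm diag}(0,1,\dots,1),\qquad Z(\beta)=\tr\big(\ext(sD)\,T_\beta\big).$$

\begin{lemma}\label{lem.trace}
$J_L(t)=t^{(n-1-w)/2}Z(\beta)$.
\end{lemma}

\begin{proof}
The partial trace over the last factor, with weight ${\rm diag}(1,s)$, sends $1$, $T_{n-1}$, $T_{n-1}^{-1}$ to $1+s$, $1$, $s$. The algebra $\mathcal H_n$ generated by the $T_j$ equals $\mathcal H_{n-1}+\mathcal H_{n-1}T_{n-1}\mathcal H_{n-1}$. Hence the weighted partial trace of $T_\beta$ over the factors $n,\dots,2$ is a scalar. Applying it to $[0]$ shows that this scalar is $Z(\beta)$.

It follows that $(1+s)Z(\beta)=\tr(\ext(sI)T_\beta)$, which is invariant under conjugation. Also $Z(\beta\sigma_n)=Z(\beta)$ and $Z(\beta\sigma_n^{-1})=sZ(\beta)$. So $t^{(n-1-w)/2}Z(\beta)$ is a link invariant. It is $1$ on the unknot, and the quadratic relation gives the skein relation.
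\end{proof}

For $r=0,\dots,N$, let $x^r$ and $y^r$ be $n$-vectors of anticommuting variables. Let $x,y$ be the resulting vectors of length $d=n(N+1)$, and let $\int$ denote the coefficient of $\prod_{r,j}y^r_jx^r_j$. Thus $\int e^{y\cdot Ax}=\det A$. Put $U_r=y^r_jx^{r-1}_jy^r_{j+1}x^{r-1}_{j+1}$ with $j=j_r$, and
$$S_t=\sum_{r=0}^Ny^r\cdot x^r+s\,y^0\cdot Dx^N-\sum_{r=1}^Ny^r\cdot B_{j_r}(s)^{c_r}x^{r-1}+\sum_{r=1}^N(1+s^{c_r})U_r.$$

\begin{lemma}\label{lem.berezin}
$Z(\beta)=\int e^{S_t}$.
\end{lemma}

\begin{proof}
For any $n\times n$ matrices $A_0,\dots,A_N$, with $x^{-1}$ standing for $x^N$, we have
\begin{equation}\label{eq.gauss}
\int\prod_{r=0}^Ne^{y^r\cdot x^r}e^{-y^r\cdot A_rx^{r-1}}=\det(I-A_0A_N\cdots A_1)=\tr\big(\ext(-A_0)\,\ext A_N\cdots\ext A_1\big).
\end{equation}
By linearity, we may replace $\ext A_r$ by a linear combination of such operators, and $e^{-y^r\cdot A_rx^{r-1}}$ by the same combination of exponentials.

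Let $D_j$ be the identity matrix with its $j$th diagonal entry replaced by $0$. Then $\Pi_j=\ext I-\ext D_j-\ext D_{j+1}+\ext(D_jD_{j+1})$. For $j=j_r$, the corresponding combination of exponentials is
$$U_r\prod_{l\neq j,j+1}e^{-y^r_lx^{r-1}_l}=U_r\,e^{-y^r\cdot B_j(s)^{c_r}x^{r-1}}.$$
As $U_r^2=0$, the operator $T_j^{c_r}$ contributes $\exp(-y^r\cdot B_j(s)^{c_r}x^{r-1}+(1+s^{c_r})U_r)$. Now take $A_0=-sD$.
\end{proof}

At $t=-1$ the quartic terms disappear, so $S_{-1}=y\cdot Qx$ for an integer matrix $Q$. Define
$$S=y\cdot Qx-\sum_{r=1}^Nc_rU_r.$$
Put $\epsilon=1+t$, so that $1+s^c=-c\epsilon+O(\epsilon^2)$. The substitution $y\mapsto y/\epsilon$ multiplies $\int$ by $\epsilon^{-d}$. It turns $S_t$ into $S/\epsilon$ plus terms that are regular at $\epsilon=0$. Therefore
\begin{equation}\label{eq.expand}
J_L(t)=t^{(n-1-w)/2}\sum_{l\geq0}\epsilon^{d-l}\int\frac{S^l}{l!}\,\Phi,
\end{equation}
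where $\Phi$ is $1$ plus terms of positive degree in $x,y$, with coefficients in $\BQ[[\epsilon]]$. Parts (a) and (b) of Theorem \ref{thm.1} thus follow from:

\begin{claim}\label{claim}
Under the hypothesis of Theorem \ref{thm.1}, put $l_0=d-\nu+k$. Then $S^l=0$ for $l>l_0$. If $\nu=km$, then $S^{l_0}$ is a multiple of the top monomial, and
$$i^{n-1-w}\int\frac{S^{l_0}}{l_0!}=i^{\sigma(L)+\nu}\lambda_m(\Sigma^2_L).$$
\end{claim}

\section{Some linear and exterior algebra}

From now on $\Sigma=\Sigma^2_L$. We write
$$B_j=B_j(-1)=I+(e_j+e_{j+1})(e_j-e_{j+1})^T,\qquad B_{(r)}=B_{j_r}^{c_r},\qquad B_\beta=B_{(N)}\cdots B_{(1)}.$$
These matrices fix $\one=(1,\dots,1)$ and preserve $\alt(v)=v_1-v_2+\dots+v_n$. Since $n$ is odd, $\BZ^n=\BZ\one\oplus\ker\alt$. Define matrices $P,E$ and a bilinear form $\omega$ by
$$(Pv)_j=2\sum_{l<j}(-1)^{l-1}v_l+(-1)^{j-1}v_j,\qquad(Ev)_j=(-1)^{j-1}v_j,\qquad\omega(u,v)=Eu\cdot Pv.$$
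Direct calculation gives $P^2=E^2=I$, $P\one=\one$, $PB_jP=EB_j^{-T}E=B_j^{-1}$, and
\begin{equation}\label{eq.omega}
\omega(u,v)+\omega(v,u)=2\alt(u)\alt(v),\qquad\omega(e_j+e_{j+1},v)=v_{j+1}-v_j.
\end{equation}

We recall the standard description of $\Sigma$ in terms of $\beta$. Let $F$ be the double cover of a disk branched over $n$ points; its boundary is connected. Then $\Sigma$ is an open book with page $F$, whose monodromy is the lift of $\beta$. The group $\pi_1F$ is the subgroup of words of even length in $\Gamma=\la g_1,\dots,g_n\,|\,g_j^2=1\ra$. The generator $\sigma_j$ lifts to a Dehn twist along a curve $\gamma_j$ that represents $g_{j+1}g_j$. It acts on $n$-tuples of involutions in any group by
\begin{equation}\label{eq.artin}
(\dots,g_j,g_{j+1},\dots)\mapsto(\dots,g_{j+1},g_{j+1}g_jg_{j+1},\dots).
\end{equation}
Let $\beta$ take the generators $(g_j)$ of $\Gamma$ to $(g'_j)$. The automorphism $\phi\colon g_j\mapsto g'_j$ restricts to the action of the monodromy on $\pi_1F$. The group $\pi_1\Sigma$ is the quotient of $\pi_1F$ by the relations $\phi(g)=g$, and
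\begin{equation}\label{eq.orb}
\Gamma/(g'_j=g_j)=\pi_1\Sigma\rtimes\la g_1\ra.
\end{equation}

We identify $H^1(F;\BZ)$ with $\BZ^n/\BZ\one$ by $v(g_jg_l)=v_j-v_l$. Then $\sigma_j$ acts by
\begin{equation}\label{eq.PL}
B_j^{-1}v=v+v(\gamma_j)(e_j+e_{j+1}),
\end{equation}
and so $\phi^*=PB_\beta P=EB_\beta^{-T}E$. The kernel of $\phi^*-1$ on $H^1(F;\BZ)$ is $H^1(\Sigma;\BZ)$, and its cokernel is $H^2(\Sigma;\BZ)\cong H_1(\Sigma;\BZ)$. We represent the basis $\alpha_1,\dots,\alpha_\nu$ by vectors in $\BZ^n$ with first entry $0$. These vectors are themselves fixed by $\phi^*$, because $\phi^*$ preserves $\alt$.

\begin{lemma}\label{lem.kernel}
The matrix $Q$ presents $H_1(\Sigma;\BZ)$. The lattices $\ker Q$ and $\ker Q^T$ have bases $\mathbf x_a$ and $\mathbf y_a$, $a=1,\dots,\nu$, given by
$$\mathbf x_a^0=\mathbf x^N_a=P\alpha_a,\quad\mathbf x_a^r=B_{(r)}\mathbf x_a^{r-1},\qquad\mathbf y_a^0=\mathbf y_a^N=E\alpha_a,\quad\mathbf y_a^r=B_{(r)}^{-T}\mathbf y_a^{r-1}.$$
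\end{lemma}

\begin{proof}
The equation $Qx=0$ says that $x^r=B_{(r)}x^{r-1}$ and $x^0=Dx^N$. Since $\alt$ is preserved, the last condition amounts to $x^0_1=0$ and $x^N=x^0$. Likewise $Q^Ty=0$ says that $y^{r-1}=B_{(r)}^Ty^r$ and $y^N=Dy^0$. Since the sum of the entries is preserved, the last condition amounts to $y^0_1=0$ and $y^N=y^0$. This gives the bases.

Unimodular row and column operations reduce $Q$, up to an identity block, to $I-DB_\beta$, and then to $I-B_\beta$ with its first row and column deleted. This last matrix represents $I-B_\beta\colon\BZ^n/\BZ\one\to\ker\alt\cong\BZ^n/\BZ\one$, which $P$ conjugates to $1-\phi^*$.
\end{proof}

Complete the $\mathbf x_a$ and the $\mathbf y_a$ to two bases of $\BZ^d$. This gives new odd coordinates: $u=(\xi_a,\eta_a)$ along the kernels, and $2(d-\nu)$ further coordinates $v$. The form $y\cdot Qx$ involves only $v$, and in these variables its matrix has determinant $\pm|\Tor H_1(\Sigma)|$. So there is an integer $\Delta=\pm|\Tor H_1(\Sigma)|$ such that every $f$ of degree $2\nu$ satisfies
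\begin{equation}\label{eq.Delta}
\int e^{y\cdot Qx}f(x,y)=\Delta\int f\Big(\sum\xi_a\mathbf x_a,\sum\eta_a\mathbf y_a\Big).
\end{equation}
The left side vanishes when $f$ has smaller degree. The signature enters through the sign of $\Delta$.

\begin{lemma}\label{lem.sign}
$i^{n-1-w}\Delta=i^{\sigma(L)+\nu}\,|\Tor H_1(\Sigma)|$.
\end{lemma}

\begin{proof}
The curves $\gamma_j$ generate $H_1(\Sigma)$. Choose $l_1,\dots,l_\nu$ so that the matrix $G=(\alpha_a(\gamma_{l_b}))$ is nonsingular. Let $L'$ be the closure of $\beta'=\beta\sigma_{l_1}\cdots\sigma_{l_\nu}$. We have $B_{l_\nu}\cdots B_{l_1}=I+V_+CV_-^T$, where $V_\pm$ has columns $e_{l_b}\pm e_{l_b+1}$ and $C$ is a unitriangular $\nu\times\nu$ matrix. By \eqref{eq.gauss},
$$Z(\beta')|_{t=-1}=\det(I-DB_{\beta'})=\int e^{y\cdot Qx}\exp(-y^0\cdot DV_+CV_-^Tx^N).$$
The last exponential has no terms of degree above $2\nu$, so \eqref{eq.Delta} computes this integral. We have $DE\alpha_a=E\alpha_a$ and
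$$E\alpha_a\cdot(e_l+e_{l+1})=(-1)^l\alpha_a(\gamma_l),\qquad(e_l-e_{l+1})\cdot P\alpha_a=(-1)^{l-1}\alpha_a(\gamma_l).$$
The integral therefore equals $\Delta(\det G)^2$, and
$$J_{L'}(-1)=i^{n-1-w-\nu}\Delta(\det G)^2\neq0.$$
In particular $\nu(L')=0$.

Adding a crossing borders a symmetrized Seifert matrix by one row and column. The absolute changes in nullity and in signature then add up to $1$; see \cite[Section 3]{Ga}. Here the nullity drops by $\nu$ in $\nu$ steps, so $\sigma(L')=\sigma(L)$. Equation \eqref{eq.det} for $L'$ finishes the proof.
\end{proof}

The next lemma is an algebraic form of stationary phase. We write $O(\ell)$ for an element of $\Lambda$ all of whose monomials have degree at least $\ell$.

\begin{lemma}\label{lem.phase}
Let $m\geq2$, $k=\lfloor\nu/m\rfloor$ and $l_0=d-\nu+k$. Let $\zeta$ be a vector of $2d$ odd elements of $\Lambda$ with linear part $(\sum\xi_a\mathbf x_a,\sum\eta_a\mathbf y_a)$. Assume that every partial derivative satisfies $\partial_lS(\zeta)=O(2m-1)$. Let $2m\,\Omega$ be the part of degree $2m$ of $\sum_l\zeta_l\,\partial_lS(\zeta)$, derivatives being taken from the left.

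Then $S^l=0$ for $l>l_0$. If $\nu=km$, then $S^{l_0}$ is a multiple of the top monomial, and
$$\int\frac{S^{l_0}}{l_0!}=\Delta\int\frac{\Omega^k}{k!}.$$
\end{lemma}

\begin{proof}
Let $\mathsf N$ be the derivation of $\Lambda$ that multiplies each monomial by its degree. The chain rule gives $\mathsf N(S(\zeta))=\sum_l(\mathsf N\zeta_l)\,\partial_lS(\zeta)$. Hence $S(\zeta)=\Omega+O(2m+2)$.

In the coordinates $(u,v)$, the vector $(x,y)$ is the sum of the linear part of $\zeta(u)$ and a vector $\iota(v)$ that is linear in $v$. The substitution $(x,y)\mapsto\zeta(u)+\iota(v)$ changes each generator by terms of degree at least 3. It is therefore an automorphism of the exterior algebra, and it fixes the top monomial. So we may replace $S$ by $S'=S(\zeta(u)+\iota(v))$.

Give weight $1$ to each $u$ and weight $m$ to each $v$. We sort the terms of $S'$ by their degree in $v$.
\begin{itemize}
\item The terms without $v$ add up to $\Omega+O(2m+2)$.
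\item The terms linear in $v$ have weight at least $m+(2m-1)>2m$, by the assumption.
\item The remaining terms are $y\cdot Qx$, and monomials of degree at least 4 with at least two factors $v$. The latter have weight greater than $2m$.
\end{itemize}
Thus $S'$ is $\Omega+y\cdot Qx$, which has weight $2m$, plus terms of greater weight.

The top monomial has weight $2m(d-\nu)+2\nu$, and every other monomial has smaller weight. Hence $S'^{\,l}=0$ for $l>d-\nu+\nu/m$. If $\nu=km$, then
$$\frac{S'^{\,l_0}}{l_0!}=\frac{(\Omega+y\cdot Qx)^{l_0}}{l_0!}=\frac{\Omega^k}{k!}\,\frac{(y\cdot Qx)^{d-\nu}}{(d-\nu)!},$$
and \eqref{eq.Delta} applies.
\end{proof}

\section{Proof of Theorem \ref{thm.1}}

\subsection{Massey products of 3-manifolds}\label{sub.massey}

We use the group-theoretic form of Massey products (compare \cite{Dw}) and take it as the definition.

Let $\Lie$ be the completed free Lie algebra over $\BQ$ on $X_1,\dots,X_\nu$, viewed inside the ring of noncommutative power series. Let $\Lie_\ell$ be its part of degree $\ell$, and put $\N_\ell=\exp(\Lie/\Lie_{\geq\ell})$. The manifold $M$ is {\em $\ell$-free} if there is a homomorphism $\theta\colon\pi_1M\to\N_\ell$ such that $\log\theta(g)$ has linear part $\sum\alpha_a(g)X_a$.

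Consider the quotient of $\pi_1M$ by the $\ell$th term of its lower central series. Its Malcev Lie algebra has $\nu$ generators and class less than $\ell$, and $\theta$ maps it onto $\Lie/\Lie_{\geq\ell}$. This map must be an isomorphism. Hence $M$ is $\ell$-free exactly when that Lie algebra is free nilpotent of class $\ell-1$. Moreover, $\theta$ is unique up to an automorphism of $\Lie/\Lie_{\geq\ell}$ with linear part the identity.

Let $\ob\in H^2(M;\Lie_\ell)$ be the obstruction to lifting $\theta$ to the central extension $\N_{\ell+1}$. It does not depend on $\theta$, since the automorphisms just mentioned lift to automorphisms of $\N_{\ell+1}$ that fix $\Lie_\ell$. Define $\mu$ by
$$(\alpha_{a_0}\cup\ob)[M]=\sum\mu(a_0,a_1,\dots,a_\ell)X_{a_1}\cdots X_{a_\ell}.$$
A change of the basis $\alpha_a$ changes $W_m$ by the same unimodular substitution in the $\xi_a$ and in the $\eta_a$. So $\lambda_m(M)$ does not depend on the basis.

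The sign of $\ob$ is a single convention, common to all $M$ and $\ell$. We choose it so that $\lambda_2$ is negative on the cover of the positive torus link $T(3,6)$. We will see that this value is then $-12$.

\begin{lemma}
For every link $L$, the cover $\Sigma$ is $3$-free.
\end{lemma}

\begin{proof}
Conjugation by $g_1$ inverts the generators $g_jg_1$ of $\pi_1\Sigma$. So the deck transformation acts by $-1$ on $H^1(\Sigma;\BQ)$. It preserves the orientation, so all triple cup products vanish. By Poincar\'e duality, all $\alpha_a\cup\alpha_b$ vanish over $\BQ$. These are the components of the obstruction to lifting from $\N_2=\BQ^\nu$ to $\N_3$.
\end{proof}

\subsection{Critical points and colorings by the supersphere}

Let $\E=\Lambda_{\rm odd}\oplus\Lambda_{\rm odd}\oplus\Lambda_{\rm even}$, with the symmetric $\Lambda_{\rm even}$-bilinear form
$$\la(x,y,\kappa),(x',y',\kappa')\ra=\kappa\kappa'-yx'-y'x.$$
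The {\em supersphere} $\BS$ is the set of vectors of norm 1 whose last entry has constant term 1. These are the vectors $(x,y,1+yx)$, and we abbreviate them by $(x,y)$. Put $o=(0,0,1)$.

A point $z\in\BS$ defines an isometric involution $\rho_z(p)=2\la p,z\ra z-p$ of $\E$. The involution determines $z$, because the first two entries of $\rho_z(o)$ are twice those of $z$. For an isometry $h$ preserving $\BS$ we have $h\rho_zh^{-1}=\rho_{hz}$. So \eqref{eq.artin} induces the following action of $\sigma_j$ on $\BS^n$:
\begin{equation}\label{eq.quandle}
(\dots,z_j,z_{j+1},\dots)\mapsto(\dots,z_{j+1},\rho_{z_{j+1}}z_j,\dots).
\end{equation}

The function $S$ leads to a second action. Write an element of $\BS^n$ as $p=(x,y)$, with $p_j=(x_j,y_j)$. For $c=\pm1$, let $\mathcal F_j^c$ change only the entries in positions $j,j+1$, where it is given by
$$x'=(1+cf)B_j^cx,\qquad y'=(1-cf)(B_j^{c})^{-T}y,\qquad f=y_jx_j+y_{j+1}x_{j+1}.$$
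In calculations with these two positions, any product of three $x$'s or of three $y$'s vanishes. Both maps preserve $f$, and so $\mathcal F_j^{1}$ and $\mathcal F_j^{-1}$ are inverse to each other.

\begin{lemma}\label{lem.crit}
Let $p^r=(x^r,y^r)\in\BS^n$ satisfy $p^r=\mathcal F_{j_r}^{c_r}(p^{r-1})$ for $r=1,\dots,N$. Then all partial derivatives of $S$ vanish at $(p^0,\dots,p^N)$, with two possible exceptions. The left derivative in $y^0$ is $x^0-Dx^N$, and the right derivative in $x^N$ is $y^N-Dy^0$.
\end{lemma}

\begin{proof}
The two exceptional derivatives are read off from the definition of $S$. Fix $r\geq1$, and put $j=j_r$ and $c=c_r$. Outside the positions $j,j+1$, the derivatives in $y^r$ and $x^{r-1}$ vanish because $p^r$ and $p^{r-1}$ agree there.

Let $g$ be the part of $y^r\cdot B_j^cx^{r-1}$ that involves the positions $j,j+1$. The block has determinant 1, so $U_r=g^2/2$. In these positions the required equations are therefore
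$$x^r=(1+cg)B_j^cx^{r-1},\qquad y^{r-1}=(1+cg)(B_j^c)^Ty^r.$$
They hold because $g=f-cf^2$ at the given point, and $f^2$ annihilates the four odd entries involved.
\end{proof}

For $p_0=(x_0,y_0,\kappa_0)\in\BS$ define
$$h_{p_0}(x,y,\kappa)=(2\kappa x_0-\kappa_0x,\ -\kappa_0^{-1}y,\ \kappa-2yx_0).$$
Using $\kappa_0x_0=x_0$, one checks that this is an invertible isometry of $\E$ that preserves $\BS$. Put
$$\Psi(p_1,\dots,p_n)=(p_1,\ h_{p_1}p_2,\ h_{p_1}h_{p_2}p_3,\ \dots).$$
This is a bijection of $\BS^n$. Both $\Psi$ and $\Psi^{-1}$ are given by odd polynomials in the coordinates, with linear part $(x,y)\mapsto(Px,Ey)$.

\begin{lemma}\label{lem.sphere}
$\Psi\mathcal F_j^{1}\Psi^{-1}$ is the map \eqref{eq.quandle}.
\end{lemma}

\begin{proof}
Call the two positions involved $1$ and $2$. The new points $p'_1,p'_2$ have coordinates
$$x_1'=(1+f)(2x_1-x_2),\quad x'_2=(1+f)x_1,\quad y'_1=-(1-f)y_2,\quad y'_2=(1-f)(y_1+2y_2).$$
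We verify three identities:
$$\text{(i) }\ p_1'=h_{p_1}p_2,\qquad\text{(ii) }\ h_{p'_1}p'_2=\rho_{p'_1}p_1,\qquad\text{(iii) }\ h_{p'_1}h_{p'_2}=h_{p_1}h_{p_2}.$$

Both sides of (i) equal $(2\kappa_2x_1-\kappa_1x_2,\,-\kappa_1^{-1}y_2)$.

By (i) applied to the pair $(p'_1,p'_2)$, the left side of (ii) is
$$\big((1+2f)(3x_1-2x_2),\ -(1-2f)(y_1+2y_2)\big).$$
Put $\vartheta=(y_1+y_2)(x_2-x_1)$. Then $\la p_1,p'_1\ra=1+\vartheta$, up to a quartic term that annihilates $x'_1$ and $y'_1$. So the right side of (ii) is
$$\big(2(1+f+\vartheta)(2x_1-x_2)-x_1,\ -2(1-f+\vartheta)y_2-y_1\big).$$
The two agree because $\vartheta(2x_1-x_2)=f(x_1-x_2)$ and $\vartheta y_2=-f(y_1+y_2)$.

For (iii), put $\psi=x_1-\kappa_1x_2$. Then
$$h_{p_1}h_{p_2}(x,y,\kappa)=(e^fx+2\kappa\psi+4x_1x_2y,\ e^{-f}y,\ \kappa+2e^{-f}y\psi).$$
This depends only on $f$, $x_1x_2$ and $\psi$. We have $f'=f$, $x'_1x'_2=x_1x_2$, and
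$$\psi'=(1+f)(x_1-x_2)+y_2x_1x_2=x_1-x_2-y_1x_1x_2=\psi.$$

Now return to the positions $j,j+1$, and let $z=\Psi(p)$ and $z'=\Psi(p')$. Applying $h_{p_1}\cdots h_{p_{j-1}}$ to (i) and (ii) gives $z'_j=z_{j+1}$ and $z'_{j+1}=\rho_{z_{j+1}}z_j$. The earlier entries are unchanged, and by (iii) so are the later ones.
\end{proof}

\subsection{Proof of Claim \ref{claim}}\label{sub.claim}

Put $\ell=2m-1$, and choose $\theta\colon\pi_1\Sigma\to\N_\ell$ as in Section \ref{sub.massey}. We will turn $\theta$ into a vector $\zeta$ to which Lemma \ref{lem.phase} applies.

\smallskip\noindent
{\em Step 1: an equivariant lift.}
Through $\theta$, conjugation by $g_1$ induces an involution $\tau$ of $\Lie/\Lie_{\geq\ell}$ with linear part $-1$. After taking $\frac12(X_a-\tau X_a)$ as new generators, we may assume that $\tau X_a=-X_a$. The same formula defines $\tau$ on $\Lie$.

Since $\tau$ negates $\log\theta(g_jg_1)$, this element is represented by a Lie polynomial $Y_j$ that has only terms of odd degree. We take $Y_1=0$. The linear part of $Y_j$ is $\sum_a(\alpha_a)_jX_a$. Define
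$$\hat\theta\colon\Gamma\to\exp(\Lie)\rtimes\BZ/2,\qquad\hat\theta(g_j)=e^{Y_j}\tau,$$
where $\tau$ also denotes the generator of $\BZ/2$. Modulo $\Lie_{\geq\ell}$, this homomorphism factors through the group \eqref{eq.orb}. Hence $\hat\theta(g'_j)=e^{Y'_j}\tau$, where
$$Y'_j\equiv Y_j+R_j\bmod\Lie_{\geq\ell+1}\qquad\text{for some }R_j\in\Lie_\ell.$$
The series $Y'_j$ also has only terms of odd degree, because $g'_j$ is an involution. Write $R=(R_1,\dots,R_n)=\sum_IR_IX_{a_1}\cdots X_{a_\ell}$, where $I=(a_1,\dots,a_\ell)$ and $R_I\in\BQ^n$.

The elements $e^{R_j}$ are central in $\N_{\ell+1}$, and $\tau$ inverts them. The identity $g'_1\cdots g'_n=g_1\cdots g_n$ therefore gives $\alt(R)=0$. For the same reason,
\begin{equation}\label{eq.defect}
\hat\theta(\phi(g_jg_l))=e^{R_j-R_l}\,\hat\theta(g_jg_l)\quad\text{in }\N_{\ell+1}.
\end{equation}

\smallskip\noindent
{\em Step 2: the Massey products.}
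The map $\hat\theta$ lifts $\theta$ over the page $F$. So $\ob$ comes from a class in
$$H^2(\Sigma,F;\Lie_\ell)\cong H^1(F,\partial F;\Lie_\ell)\cong H^1(F;\Lie_\ell).$$
A loop $g$ in $F$, based on the boundary, sweeps out a 2-cell with boundary $\phi(g)g^{-1}$. By \eqref{eq.defect}, the class in question is therefore $R$. It follows that $(\alpha_a\cup\ob)[\Sigma]$ is the cup product of $R$ and $\alpha_a$ on $F$, up to a universal sign.

Compare \eqref{eq.PL} with the Picard-Lefschetz formula. This shows that $e_j+e_{j+1}$ is Poincar\'e dual to $\gamma_j$, again up to a universal sign. These vectors span $\ker\alt$. By \eqref{eq.omega} we conclude that
\begin{equation}\label{eq.mu}
\omega(R_I,\alpha_a)=-\omega(\alpha_a,R_I)=\delta\,\mu(a,I).
\end{equation}
Here $\delta=\pm1$ depends only on conventions, and not on $n$, $\beta$ or $\ell$.

\smallskip\noindent
{\em Step 3: an approximate coloring.}
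Define operators on $\E$ by
$$A_a(x,y,\kappa)=(\xi_a\kappa,\ \eta_a\kappa,\ \eta_ax+y\xi_a).$$
They are skew-adjoint, they anticommute with $\rho_o$, and they raise degrees in $\Lambda$ by one. Thus $X_a\mapsto2A_a$, $\tau\mapsto\rho_o$ defines an action of $\exp(\Lie)\rtimes\BZ/2$ by isometries that preserve $\BS$. Note that
\begin{equation}\label{eq.A}
A_ao=(\xi_a,\eta_a,0),\qquad A_aA_bo=q_{ab}\,o.
\end{equation}

The element $e^{Y_j}\tau=e^{Y_j/2}\tau e^{-Y_j/2}$ acts as $\rho_{z_j}$, where $z_j=e^{Y_j/2}o$. Likewise $\hat\theta(g'_j)$ acts as $\rho_{z'_j}$, where $z'_j=e^{Y'_j/2}o$. Hence $\beta$ takes $z$ to $z'$ under the action \eqref{eq.quandle}. We have $z_1=o$, and the linear part of $z$ is $(\sum\xi_a\alpha_a,\sum\eta_a\alpha_a)$. By \eqref{eq.A}, the odd coordinates satisfy
\begin{equation}\label{eq.error}
z'-z=4^{m-1}\sum_I(R_I\xi_{a_1},\ R_I\eta_{a_1})\,q_I+O(\ell+2),\qquad q_I=q_{a_2a_3}\cdots q_{a_{\ell-1}a_\ell}.
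\end{equation}

\smallskip\noindent
{\em Step 4: the value of the action.}
Put $p^0=\Psi^{-1}(z)$ and $p^r=\mathcal F_{j_r}^{c_r}(p^{r-1})$, and let $\zeta$ consist of the coordinates $(x^r,y^r)$ of all the $p^r$. By Lemma \ref{lem.kernel}, the linear part of $\zeta$ is $(\sum\xi_a\mathbf x_a,\sum\eta_a\mathbf y_a)$.

By Lemma \ref{lem.sphere}, $p^N=\Psi^{-1}(z')$. So $p^N-p^0=O(\ell)$, and its part of degree $\ell$ is obtained by applying $(P,E)$ to \eqref{eq.error}. Since $p^0_1=o$, we have $Dx^0=x^0$ and $Dy^0=y^0$. Lemma \ref{lem.crit} now shows that all partial derivatives of $S$ at $\zeta$ are $O(\ell)$, and that
$$\sum_l\zeta_l\,\partial_lS(\zeta)=(y^N-y^0)\cdot x^N-y^0\cdot(x^N-x^0).$$
Taking the part of degree $2m$ and using \eqref{eq.mu}, we obtain
\begin{align*}
2m\,\Omega&=4^{m-1}\sum_{a,I}\big(\omega(R_I,\alpha_a)\,\eta_{a_1}\xi_a-\omega(\alpha_a,R_I)\,\eta_a\xi_{a_1}\big)q_I\\
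&=4^{m-1}\delta\sum_{a,I}\mu(a,I)\,q_{aa_1}q_I.
\end{align*}
That is, $\Omega=\delta W_m(\Sigma)$. Lemmas \ref{lem.phase} and \ref{lem.sign} now give the claim, and hence \eqref{eq.main}, with $\delta^k\lambda_m$ in place of $\lambda_m$.

It remains to determine $\delta$. The link $T(3,6)$ has $\nu=2$, $\sigma=-8$ and $J=t^{-5}+t^{-7}+2t^{-12}$. For this link, the formula just proved reads $-\delta\lambda_2=J'(-1)=12$. So $\lambda_2\neq0$, and the convention of Section \ref{sub.massey} gives $\delta=1$. This proves Claim \ref{claim}, and with it parts (a) and (b) of Theorem \ref{thm.1}. \qed

\subsection{Links that attain the bound}

We first construct a link of nullity $m$ whose cover is $(2m-1)$-free and has $\lambda_m\neq0$. Consider the Lie monomial of degree $2m-1$
$$Y=[[\cdots[[[[X_1,X_2],X_2],X_3],X_3]\cdots,X_m],X_m].$$
We use two facts about Milnor invariants.
\begin{itemize}
\item There is an $m$-component link $K$ whose Milnor invariants of length less than $2m$ vanish, and whose invariants of length $2m$ are the coefficients of the sum of the $2m$ cyclic rotations of $X_1Y$. This is a case of the realization theorem for first nonvanishing invariants \cite{Or,C2}.
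\item The first nonvanishing Milnor invariants add under componentwise connected sum of links \cite{C2,Kr}.
\end{itemize}

Take zero-framed annuli along the components of $K$, and join each of them to a small disk by a band. Let $L_m$ be the boundary of this surface. Its Seifert matrix is the zero $m\times m$ matrix, so $H_1(\Sigma^2_{L_m})=\BZ^m$.

By \cite[Section 2]{AK}, the cover is obtained by surgery on the link formed by the cores of the 1-handles of the surface together with their images under a half turn. The linking matrix is the symmetrized Seifert matrix. In our case this is zero-framed surgery on a componentwise connected sum $K'$ of $K$ and a copy of $K$ with all orientations reversed. Reversal does not change Milnor invariants of even length. So the first nonvanishing invariants of $K'$ are twice those of $K$.

The longitudes of $K'$ lie in the $(2m-1)$st term of the lower central series. By Milnor's presentation of the nilpotent quotients, the group of $K'$ maps to $\N_{2m}$, with the chosen meridians going to $e^{X_a}$ and the longitudes going into $\exp\Lie_{2m-1}$. Hence the cover is $(2m-1)$-free, and the obstruction on the $a$th surgery disk is the $a$th longitude. Its numbers $\mu$ are thus the Milnor invariants of $K'$, up to a common sign.

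Give the word $X_{a_1}\cdots X_{a_{2m}}$ the value $q_{a_1a_2}\cdots q_{a_{2m-1}a_{2m}}$. By \eqref{eq.A}, this is the factor by which $A_{a_1}\cdots A_{a_{2m}}$ multiplies $o$. A direct calculation gives
$$[[A_1,A_a],A_a]=3\eta_a\xi_aA_1.$$
So $X_1Y$ has value $2\cdot3^{m-1}\eta_1\xi_1\cdots\eta_m\xi_m$. Values are unchanged when a word is rotated by two letters or reversed. The reverse of $X_1Y$ is its rotation $YX_1$, because $Y$ is a Lie element of odd degree. Thus all $2m$ rotations have the same value, and
$$\lambda_m(\Sigma^2_{L_m})=\pm4\cdot12^{m-1}.$$
By parts (a) and (b), $J_{L_m}$ vanishes at $-1$ to order exactly $m-1$.

For general $\nu$, take a connected sum of $k$ copies of $L_m$ and $\nu-km$ copies of the 2-component unlink. The cover is the connected sum of the covers, so it is $(2m-1)$-free and has $b_1=\nu$. The Jones polynomial is multiplicative, so its order of vanishing is $k(m-1)+\nu-km=\nu-k$. This proves part (c). \qed

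\subsection{Proof of Corollary \ref{cor.slice}}

Choose a locally flat concordance from $L$ to the unlink. By Alexander duality, its exterior has trivial homology relative to either end. By the transfer sequence, the same holds with $\BZ/2$ coefficients for the double cover of the exterior. The branched double cover of the concordance is therefore a rational homology cobordism from $\Sigma^2_L$ to $\#^{c-1}S^1\times S^2$.

By Stallings' theorem \cite[Section 7]{St}, a map that is bijective on $H_1(-;\BQ)$ and onto on $H_2(-;\BQ)$ induces isomorphisms of the Malcev completions of all lower central quotients of the fundamental groups. Hence $\nu(L)=c-1$, and $\Sigma^2_L$ is $\ell$-free for every $\ell$. Theorem \ref{thm.1}(a) with $m>c$ shows that $J_L$ vanishes at $-1$ to order at least $c-1$. Since $t^{(c-1)/2}J_L\in\BZ[t^{\pm1}]$, we get $\hat J_L\in\BZ[t^{\pm1}]$.

For the congruence, define $\hat J$ for all links by the same quotient, with $\hat J_\emptyset=1$. Put $\Theta_L=\sum_{L'\subset L}(-1)^{|L|-|L'|}\hat J_{L'}$. We use two results of H.~Murakami on nonempty links with vanishing linking numbers.
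\begin{itemize}
\item $\Theta_L$ vanishes at $t=1$ to order at least $|L|+1$. Its coefficient of $(t-1)^{|L|+1}$ is a multiple of the coefficient of $z^{|L|+1}$ in the Conway polynomial \cite{M2}; see also \cite[Sections 4 and 5]{LW}.
\item $\hat J_L(i)=\pm1$ \cite{M1}.
\end{itemize}
For two components, the Conway coefficient in question is $\pm\bar\mu(1122)$ \cite{C1}, which vanishes on topologically slice links. All sublinks of $L$ are slice. So modulo $(t-1)^4$ we have
$$\hat J_L=1+\sum_{\emptyset\neq L'\subset L}\Theta_{L'}\equiv1+\sum_a(J_{K_a}-1)\equiv\prod_aJ_{K_a}.$$
Thus $\hat J_L-\prod_aJ_{K_a}$ is divisible by $(t-1)^4$ in $\BZ[t^{\pm1}]$. Its value at $i$ lies in $\{0,\pm2\}$ and is divisible by $(i-1)^4=-4$, so it is $0$. The difference is therefore divisible by $(t-1)^4(t^2+1)$, whose value at $-1$ is $32$. \qed

\section{Proof of Theorem \ref{thm.2}}

We return to Lemma \ref{lem.berezin}, this time without rescaling. Since $t=\epsilon-1$ is a unit of $\BZ[[\epsilon]]$, we can write
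$$S_t=y\cdot Qx+\epsilon\sum_lb_l\,\mathsf m_l,\qquad b_l\in\BZ[[\epsilon]].$$
Here each $\mathsf m_l$ is a monomial with one $x$ and one $y$, or with two of each. As $\mathsf m_l^2=0$,
$$Z(\beta)=\int e^{y\cdot Qx}\prod_l(1+\epsilon\,b_l\mathsf m_l).$$
The integral of $e^{y\cdot Qx}$ against a monomial with $e$ distinct $x$'s and $e$ distinct $y$'s is, up to sign, a minor of $Q$ of size $d-e$. So the coefficient of $\epsilon^j$ in $Z(\beta)$ is an integer combination of minors of $Q$ of size at least $d-2j$.

By Lemma \ref{lem.kernel}, $Q$ presents $H_1(\Sigma^2_L;\BZ)$. These minors therefore lie in the $2j$th Fitting ideal of that group, which is generated by $d_1\cdots d_{r-2j}$.

Finally, $w\equiv n-|L|\bmod2$. By Lemma \ref{lem.trace}, $t^{(|L|-1)/2}J_L$ is thus $Z(\beta)$ times an integer power of $t$. Hence $a_j$ is an integer combination of the coefficients of $1,\epsilon,\dots,\epsilon^j$ in $Z(\beta)$. The Fitting ideals increase with their index, so $a_j$ is a multiple of $d_1\cdots d_{r-2j}$. \qed

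\end{document}
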